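\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\tn}[1]{{|\!|\!|#1|\!|\!|}}
\let\div\relax
\DeclareMathOperator{\div}{div}

\title[Mean field limit at regularity $-1/(2H)$]{Distribution dependent SDEs driven by fractional Brownian motion: the mean field limit at regularity $-1/(2H)$}
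\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study systems of $N$ particles on the torus with a distributional interaction kernel $K$, driven by independent fractional Brownian motions of Hurst parameter $H\in(0,1/2]$. The only assumption on the kernel is
\[
K,\ \div K\in B^{-1/(2H)}_{2,2}.
\]
We show that the associated distribution dependent SDE is locally well-posed, and globally so if $\div K$ is bounded below. For as long as its solution exists, it is the mean field limit of the particles, with the optimal rate $N^{-1/2}$ for trajectories and with Gaussian fluctuations. The regularity required of $K$ cannot be lowered. For divergence free kernels it is a full derivative below the Catellier--Gubinelli threshold, and the result is new for Brownian motion too. We also obtain weak well-posedness of fractional SDEs with supercritical divergence free drift. The proofs rest on an energy method for fractional Brownian motion.
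\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the distribution dependent SDE (DDSDE)
\begin{equation}\label{eq:ddsde}
X_t=\xi+\int_0^t (K\ast\rho_s)(X_s)\dd s+W_t,\qquad \rho_t=\mathcal L(X_t),
\end{equation}
and the particle system which it is meant to describe,
\begin{equation}\label{eq:ips}
X^{i,N}_t=\xi^i+\frac1{N-1}\sum_{j\neq i}\int_0^t K(X^{i,N}_s-X^{j,N}_s)\dd s+W^i_t,\qquad i=1,\dots,N.
\end{equation}
Here $K$ is a periodic vector valued distribution, $W$ is a fractional Brownian motion (fBm) of Hurst parameter $H$ independent of $\xi$, and $(\xi^i,W^i)$ are independent copies of $(\xi,W)$.

Building on Catellier and Gubinelli \cite{CG}, Galeati, Harang and Mayorcas \cite{GHM} proved that \eqref{eq:ddsde} is well-posed when
\begin{equation}\label{eq:CG}
K\in B^\alpha_{\infty,\infty},\qquad \alpha>1-\frac1{2H}.
\end{equation}
They asked whether \eqref{eq:ips} converges to \eqref{eq:ddsde}, and whether one can go below the threshold in \eqref{eq:CG}. They also identified the main obstacle. For $H\ne1/2$ there is no It\^o calculus and no parabolic equation for the law, so the energy and entropy methods of the Brownian theory are not available.

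Galeati, L\^e and Mayorcas \cite{GLM} answered the first question under \eqref{eq:CG}, with rate $N^{-1/2}$; see also \cite{Han} for kernels which are functions. On the second question, Anzeletti, Galeati, Richard and Tanr\'e \cite{AGRT} constructed solutions of \eqref{eq:ddsde} for $\alpha>1-1/H$. They proved uniqueness, for bounded initial densities, when $K\in B^\alpha_{p,\infty}$ with $\alpha>1-1/(2H)$ and $\alpha-d/p>1-1/H$. The mean field limit in their regime is stated as open in \cite{GLM}. For standard SDEs, Butkovsky and Mytnik \cite{BM} proved weak well-posedness for $\alpha>1/2-1/(2H)$, and strong well-posedness is known in several scaling subcritical regimes \cite{GG,BLM}.

For Brownian noise, Jabin and Wang \cite{JW} proved the mean field limit for $K,\div K\in W^{-1,\infty}$, and Gaussian fluctuations for singular kernels were obtained in \cite{WZZ}. The duality method of Bresch, Duerinckx and Jabin \cite{BDJ} covers $K,\div K\in L^2$, with improvements for even or odd kernels, and does not need any noise. It also gives information on fluctuations \cite{DJ}. For fBm, Gaussian fluctuations are known for smooth kernels \cite{CDFM}. The bibliography of \cite{HZZ} lists a work on the singular case, which we have not seen.

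We address both questions of \cite{GHM} at once. For $H\le1/2$ we prove well-posedness of \eqref{eq:ddsde}, convergence of \eqref{eq:ips} at rate $N^{-1/2}$ and a central limit theorem under the condition
\begin{equation}\label{eq:class}
K,\ \div K\in B^{-1/(2H)}_{2,2}.
\end{equation}
No symmetry, smallness or pointwise bound is required, and $K$ may be singular at every point. Compared with \eqref{eq:CG}, regularity is measured in $L^2$ instead of $L^\infty$, and the divergence free part of $K$ may be one derivative rougher. In high dimension the class is far beyond the scaling subcritical range. At $H=1/2$ it replaces the space $W^{-1,\infty}$ of \cite{JW} by $W^{-1,2}$. The regularity required of $K$ is optimal: for certain divergence free kernels which miss \eqref{eq:class} only logarithmically, the regularised particle systems are not even tight.

The proofs have three ingredients.
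\begin{enumerate}[label=\arabic*.]
\item \emph{Reversibility.} For $H\le1/2$, fBm is a limit of sums of independent stationary Ornstein--Uhlenbeck processes. Such superpositions are an old device \cite{Man}. Unlike the Markovian lift driven by a single Brownian motion \cite{CC}, they are reversible. This makes available the $H_{-1}$ estimates of Kipnis and Varadhan \cite{KV}, and the forward-backward martingales of \cite{LZ} used in the It\^o trick of \cite{GJ}. The resulting energy estimate gains $1/(2H)$ derivatives and depends on the drift only through its divergence.
\item \emph{Splitting of past and future.} The past and future increments of fBm are at a positive angle, in the sense of Helson and Szeg\H o \cite{HS}. Hence a fixed fraction of the noise can be averaged out of the past and of the future independently. This replaces the Markov property in stability estimates.
\item \emph{An Osgood inequality for the particle system.} As in \cite{BDJ}, we integrate a bounded solution of the backward $N$-particle equation against the tensorised mean field law. The error is the doubly centred pair sum familiar from \cite{JW,BDJ}. We use no hierarchy. Instead we square the solution and absorb the singular part of the error in the Dirichlet form. What is left has almost exponential tails, and Osgood's lemma closes the estimate.
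\end{enumerate}

The method is restricted to $H\le1/2$. We work on the torus with a regular initial density, and our rate holds in probability. Within the class \eqref{eq:CG}, the results of \cite{GLM} are free of these restrictions. We do not know whether the condition on $\div K$ in \eqref{eq:class} is optimal.

The paper is organised as follows. Section \ref{sec:main} contains the results and examples. Section \ref{sec:sde} develops the energy method for standard SDEs. Section \ref{sec:proofs} treats the DDSDE and the mean field limit, and Section \ref{sec:refined} the fluctuations and optimality. Two inequalities are proved in Appendix \ref{app}.

\subsection{Notations, conventions and well-known facts}
Throughout, $H\in(0,1/2]$, $T<\infty$ and
\[
\kappa:=\frac1{2H}\ge1,\qquad \omega(t):=t^{H-1/2}.
\]
Note that $\omega\in L^2(0,T)$. We write $A\lesssim B$ if $A\le CB$ for a constant $C$, which may always depend on $d,H,T$, and $C_T=C([0,T];\RR^d)$.

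The torus $\TT^d=\RR^d/(2\pi\mathbb Z)^d$ carries the normalised Lebesgue measure. Processes take values in $\RR^d$ and start in $[0,2\pi)^d$. Functions of $x$ are periodic, and time marginals are projected to $\TT^d$ and identified with their densities. For Besov spaces we refer to \cite{BCD}. We set $\cH^s=B^s_{2,2}(\TT^d)$ and
\[
\|f\|_s^2=\sum_k\langle k\rangle^{2s}|\hat f(k)|^2,\qquad \|f\|_*=\|f\|_{L^2_T\cH^{-\kappa}},\qquad
\tn{\rho}_t=\sup_{r\le t}\|\rho_r\|_0+\|\rho\|_{L^2(0,t;\cH^\kappa)}.
\]
We often use $\|f\ast g\|_{C^0}\le\|f\|_{-s}\|g\|_s$. A function is \emph{regular} if it is smooth in space and all its spatial derivatives, including that of order zero, are bounded and jointly continuous in time and space.

For a drift $b$ we consider the SDE
\begin{equation}\label{eq:sde}
X_t=\xi+\int_0^tb_s(X_s)\dd s+W_t,
\end{equation}
and we set $\Lambda_t(b)=\int_0^t\|(\div b_s)^-\|_{L^\infty}\dd s$. If $b\in L^1_TC^1$, then $\Phi_{s,t}(x;w)$ denotes the flow of \eqref{eq:sde} with $W$ replaced by $w\in C_T$. It depends only on the increments of $w$ on $[s,t]$, and its Jacobian determinant is at least $e^{-\Lambda_t(b)}$. For regular $\phi=\phi(x)$ and $f=f_t(x)$ we put
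\begin{equation}\label{eq:psi}
\psi_t(x;w)=\phi(\Phi_{t,T}(x;w))+\int_t^Tf_r(\Phi_{t,r}(x;w))\dd r.
\end{equation}
Weak solutions are adapted to a filtration for which $W$ is an fBm. If $b\in L^2_TC^0$, the integral in \eqref{eq:sde} has Cameron--Martin norm at most $C\|b\|_{L^2_TC^0}$. By Girsanov's theorem \cite{NO}, equation \eqref{eq:sde} then has a weak solution, unique in law, whose law depends continuously on $b\in L^2_TC^0$.

\section{Main results}\label{sec:main}

\begin{defn}
We denote by $\cK$ the space of $\RR^d$-valued distributions on $\TT^d$ such that
\[
\|K\|_{\cK}:=\|K\|_{-\kappa}+\|\div K\|_{-\kappa}<\infty.
\]
For $K\in\cK$, a \emph{solution} of \eqref{eq:ddsde} on $[0,T]$ is a weak solution with $\rho\in L^2_T\cH^\kappa$.
\end{defn}

For such a solution $K\ast\rho\in L^2_TC^0$, so the integral in \eqref{eq:ddsde} is a Lebesgue integral. In all statements on \eqref{eq:ddsde} and \eqref{eq:ips}, \emph{the initial density $\rho_0$ is Lipschitz and strictly positive}.

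\begin{thm}\label{thm:ddsde}
Let $K\in\cK$.
\begin{enumerate}[label=\roman*.]
\item Equation \eqref{eq:ddsde} has a solution on $[0,T]$ for some $T>0$. If the distribution $\div K$ is bounded below, this holds for every $T$.
\item Any solution $X$ on $[0,T]$ is strong, and is unique pathwise and in law. Moreover there are $r,C>0$ such that, whenever $\|K'-K\|_\cK<r$, the equation with kernel $K'$ and the same $(\xi,W)$ has a solution $X'$ on $[0,T]$, and
\[
\|\rho'\|_{L^2_T\cH^{\kappa+1}}\le C,\qquad \sup_{t\le T}|X'_t-X_t|+\tn{\rho'-\rho}_T\le C\|K'-K\|_\cK .
\]
\end{enumerate}
\end{thm}

\begin{defn}\label{def:ips}
An \emph{$N$-particle system with kernel} $K\in\cK$ is any limit in law of the solutions $(X^{i,N},\xi^i,W^i)_{i\le N}$ of \eqref{eq:ips}, along a sequence of smooth kernels converging to $K$ in $\cK$.
\end{defn}

Such systems exist for smooth $K$, and for every divergence free $K\in\cK$ by Theorem \ref{thm:sde} below. The next two theorems are the main results of the paper. They cover both the singular system, for which $K_N=K$, and regularisations at an arbitrary scale.

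\begin{thm}[Mean field limit]\label{thm:mf}
Let $K\in\cK$ and suppose that \eqref{eq:ddsde} has a solution on $[0,T]$. Let $K_N\to K$ in $\cK$, and let $(X^{i,N})_{i\le N}$ be any $N$-particle system with kernel $K_N$. Denote by $\bar X^{i,N}$ and $\bar X^i$ the solutions of \eqref{eq:ddsde} with data $(\xi^i,W^i)$ and kernels $K_N$ and $K$ respectively. There are $C,\vartheta>0$, depending only on $K,\rho_0,T,H,d$, such that
\begin{equation}\label{eq:rate}
\limsup_{N\to\infty}\PP\Big(\sup_{t\le T}|X^{1,N}_t-\bar X^{1,N}_t|>\frac R{\sqrt N}\Big)\le CR^{-\vartheta}\qquad\forall\,R>0.
\end{equation}
In particular $\sup_{t\le T}|X^{1,N}_t-\bar X^1_t|$ is $O(N^{-1/2}+\|K_N-K\|_\cK)$ in probability, and $\mathcal L(X^{1,N},\dots,X^{k,N})\rightharpoonup\mathcal L(X)^{\otimes k}$ on $C_T^k$ for every $k$.
\end{thm}

\begin{thm}[Gaussian fluctuations]\label{thm:clt}
In the setting of Theorem \ref{thm:mf}, let $\rho^N_t=\mathcal L(\bar X^{1,N}_t)$ and
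\[
\eta^N_t=\sqrt N\Big(\frac1N\sum_{i=1}^N\delta_{X^{i,N}_t}-\rho^N_t\Big).
\]
Then $(\langle\eta^N_t,\phi\rangle)_{t\le T,\,\phi\in C^\infty}$ converges in finite dimensional distributions to a centred Gaussian field. Its covariance is $\operatorname{Cov}(\Gamma_{t,\phi},\Gamma_{t',\phi'})$, where $\Gamma$ is defined in \eqref{eq:Gamma}. It does not depend on the sequence $K_N$.
\end{thm}

Neither the rate nor the regularity required of $K$ can be improved.

\begin{prop}\label{prop:sharp}
Let $d\ge2$ and $\rho_0\equiv1$. For a finitely supported real sequence $a$, consider the divergence free kernel $K(x)=e_2\sum_{j\ge1}a_j2^{j\kappa}\cos(2^jx_1)$, for which $\|K\|_\cK\asymp\|a\|_{\ell^2}$. There is $c>0$, independent of $a$ and $N\ge2$, such that
\[
\PP\big(|X^{1,N}_T-\bar X^1_T|\ge c\|a\|_{\ell^2}N^{-1/2}\big)\ge c.
\]
\end{prop}

The infinite series with $a_j=j^{-1/2}$ belongs to $B^{-\kappa}_{\infty,r}$ for every $r>2$. By Proposition \ref{prop:sharp}, the systems defined by its partial sums are not tight for any $N$, and they have no mean field limit if the cutoff is removed fast enough.

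The method also gives a result on standard SDEs, with a solution concept modelled on \cite{GJ,GP}. Let $\sigma_H\in(0,1)$ be the constant of Lemma \ref{lem:split}, and let $\bar\sigma_H=(1-\sigma_H^2)^{1/2}$. Given $(X,W)$, take an independent fBm $\hat W$ and set $W'=\bar\sigma_HW+\sigma_H\hat W$. Thus $W'$ is a noisy observation of $W$, and
\begin{equation}\label{eq:obs}
W=\bar\sigma_HW'+\sigma_HW''\quad\text{with $W',W''$ independent fBms.}
\end{equation}

\begin{defn}\label{def:energy}
Let $b\in L^2_T\cH^{-\kappa}$. A continuous process $X$, together with an fBm $W$, is an \emph{energy solution} of \eqref{eq:sde} if the following hold.
\begin{enumerate}[label=\roman*.]
\item For every $t$, $X|_{[0,t]}$ and $W$ are conditionally independent given $W|_{[0,t]}$.
\item There is a constant $C$ such that, for all $t$ and all regular $f$, almost surely
\[
\EE\big[|f_t(X_t)|\,\big|\,W\big]\le C\|f_t\|_{L^1},\qquad
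\EE\Big[\sup_{r\le T}|I_r(f)|^2\,\Big|\,W'\Big]\le C\|f\|_*^2,
\]
where $I_r(f)=\int_0^rf_s(X_s)\dd s$.
\item $X=X_0+I(b)+W$, where $I$ is extended to $L^2_T\cH^{-\kappa}$ by continuity.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:sde}
Let $\xi$ have a bounded density and let $b\in L^2_T\cH^{-\kappa}$ be divergence free. If regular divergence free drifts $b^j$ converge to $b$ in this space, then the corresponding solutions of \eqref{eq:sde} are tight and all their limit points are energy solutions. If in addition $b\in L^p_TB^\alpha_{p,p}$ with
\begin{equation}\label{eq:uniq}
p\in[2,\infty),\qquad 0>\alpha>\max\Big\{-\frac1{2H},\ 1-\frac1H+\frac1{Hp}\Big\},
\end{equation}
then energy solutions are unique in law.
\end{thm}

Scaling subcriticality would require $\alpha-d/p>1-1/H+1/(Hp)$, whereas \eqref{eq:uniq} does not involve the dimension. For $H=1/2$ it is, up to endpoints, the condition of Gr\"afner and Perkowski \cite{GP}; see also \cite{HZ}. If $K$ is divergence free, then so is the drift of \eqref{eq:ips} on $\TT^{Nd}$, and it has the same Besov regularity as $K$. Theorem \ref{thm:sde} thus constructs the singular particle system, and characterises it when $K\in B^\alpha_{p,p}$ with \eqref{eq:uniq}.

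\subsection{Examples}

\begin{ex}
The space $\cK$ is the sum of $\cH^{1-\kappa}$ and of the divergence free fields in $\cH^{-\kappa}$. In particular it contains the class \eqref{eq:CG}. In that class $K\ast\rho\in L^1_TC^1$ for all $T$ by \cite[Lemma 5.1]{GHM}, so by Corollary \ref{cor:stab} our results hold on every time interval.
\end{ex}

\begin{ex}
Suppose that $|\hat K(k)|\lesssim\langle k\rangle^{\gamma-d}$, as for a singularity of type $|x|^{-\gamma}$. Then $K\in\cK$ if $\gamma<\frac d2+\frac1{2H}-1$, or if $\div K=0$ and $\gamma<\frac d2+\frac1{2H}$. Condition \eqref{eq:CG} requires $\gamma<\frac1{2H}-1$. For the surface quasi-geostrophic kernel ($d=\gamma=2$) the results hold globally for all $H<1/2$, instead of $H<1/6$.
\end{ex}

\begin{ex}
Let $d\ge2$ and let $K$ be a realisation of divergence free white noise, so that $K\in B^{-d/2-\eps}_{\infty,\infty}$ for all $\eps>0$. If $H<1/d$, the particle system has a unique energy solution, and Theorems \ref{thm:mf} and \ref{thm:clt} hold globally. Condition \eqref{eq:CG} requires $H<1/(d+2)$.
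\end{ex}

\section{SDEs driven by fBm}\label{sec:sde}

\subsection{Reversible approximations of fBm}

\begin{lem}
For each $n$ there are $m\in\mathbb N$ and $a_l,\lambda_l>0$, $l\le m$, such that the functions $v_n(t)=2\sum_la_l(1-e^{-\lambda_lt})$ satisfy $v_n(t)\le t^{2H}$ and $v_n(t)\to t^{2H}$ for all $t\ge0$.
\end{lem}

\begin{proof}
For $H<1/2$ we have $t^{2H}=c_H\int_0^\infty(1-e^{-\lambda t})\lambda^{-1-2H}\dd\lambda$. Restrict the integral to $[1/n,n+1)$, and in the exponential round $\lambda$ down to a multiple of $1/n$. For $H=1/2$ take $v_n(t)=n(1-e^{-t/n})$.
\end{proof}

Let $Y=(Y_l)_{l\le m}$ be the stationary solution of $\dd Y_l=-\lambda_lY_l\dd t+\sqrt{2\lambda_l}\dd B_l$, where the $B_l$ are independent Brownian motions in $\RR^d$. It is reversible for the standard Gaussian measure $\mathcal N$ on $\RR^{md}$, and its generator is
\[
S=-D^*D,\qquad D=(\sqrt{\lambda_l}\,\nabla_{y_l})_{l\le m}.
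\]
Put $\ell(y)=\sum_l\sqrt{a_l}\,y_l$ and $W^{(n)}_t=\ell(Y_t)-\ell(Y_0)$. This Gaussian process has stationary increments, with covariance $v_n(t)I_d$ over a time $t$. By Kolmogorov's criterion it converges to $W$ in law on $C_T$, with uniformly bounded moments. Let $Y^y$ denote the Ornstein--Uhlenbeck process started at $y$. Since $v_n$ is concave, we have in operator norm
\begin{equation}\label{eq:omega}
|D\ell(Y^y_t)|^2=\sum_la_l\lambda_le^{-2\lambda_lt}=\tfrac12v_n'(2t)\le\frac{v_n(2t)}{4t}\le\omega(t)^2.
\end{equation}

We work on $E=\TT^d\times\RR^{md}$, with points $z=(\theta,y)$ and measure $\pi=\dd\theta\otimes\mathcal N$. The norm of $L^2(\pi)$ is $\|\cdot\|_\pi$. We set $x(z)=\theta+\ell(y)$ and $f^\sharp(z)=f(x(z))$. If $X$ solves \eqref{eq:sde} with regular $b$ and noise $W^{(n)}$, then its \emph{lift} $Z=(X-\ell(Y),Y)$ is a diffusion on $E$ with generator $S+b_t^\sharp\cdot\nabla_\theta$. The coefficients have bounded derivatives, so the backward Kolmogorov equations with regular data which appear below have regular solutions.

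For smooth $f$ on $\TT^d$ let $\chi_f=\int_0^\infty e^{-t}e^{tS}f^\sharp\dd t$, so that $f^\sharp=\chi_f-S\chi_f$. For bounded Lipschitz $G$ this gives
\begin{equation}\label{eq:chi}
\int f^\sharp G\dd\pi=\int(\chi_fG+D\chi_f\cdot DG)\dd\pi .
\end{equation}
We have $\int f^\sharp e^{tS}f^\sharp\dd\pi=\sum_k|\hat f(k)|^2e^{-|k|^2v_n(t)/2}$. Taking $G=\chi_f$ in \eqref{eq:chi}, we obtain
\[
\|f\|_{(n)}^2:=\|\chi_f\|_\pi^2+\|D\chi_f\|_\pi^2=\sum_k|\hat f(k)|^2\int_0^\infty e^{-t-|k|^2v_n(t)/2}\dd t.
\]
The last integral is at most $1$, and its limit is at most $C\langle k\rangle^{-1/H}$. Together with \eqref{eq:omega}, this yields
\begin{equation}\label{eq:chibounds}
\|f\|_{(n)}\le\|f\|_0,\qquad\lim_{n\to\infty}\|f\|_{(n)}\lesssim\|f\|_{-\kappa},\qquad
\|\chi_f\|_{L^\infty}+\|D\chi_f\|_{L^\infty}\lesssim\|f\|_{C^1}.
\end{equation}
Here and below, constants never depend on $n$.

\subsection{Energy estimates}
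In this subsection the noise is $w+\sigma W$, with $w\in C_T$ and $\sigma\in(0,1]$. Constants may depend on $\sigma$ but not on $w$. In the proofs we may take $w=0$, since translating $b_t,f_t$ by $w_t$ and $\phi$ by $w_T$ changes no norm. We may also take $\sigma=1$, since otherwise it suffices to replace $\ell$ by $\sigma\ell$.

\begin{prop}\label{prop:energy}
Let $b,\phi,f$ be regular, with $\Lambda_T(b)\le R$, and let $u_t=\EE\,\psi_t(\cdot\,;w+\sigma W)$. Then
\[
\tn{u}_T+\EE\big[\|\psi_0(\cdot\,;w+\sigma W)\|_0^2\big]^{1/2}\lesssim_R\|\phi\|_0+\|f\|_*.
\]
\end{prop}

\begin{proof}
Use the noise $W^{(n)}$, and let $U$ solve
\begin{equation}\label{eq:back}
\partial_tU+SU+b^\sharp\cdot\nabla_\theta U+f^\sharp=0,\qquad U_T=\phi^\sharp.
\end{equation}
Testing with $U$ and using \eqref{eq:chi}, we find
\begin{align*}
-\frac{\dd}{\dd t}\|U\|_\pi^2+2\|DU\|_\pi^2&=-\int(\div b)^\sharp U^2\dd\pi+2\int f^\sharp U\dd\pi\\
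&\le\big(1+\|(\div b)^-\|_{L^\infty}\big)\|U\|_\pi^2+\|DU\|_\pi^2+\|f\|_{(n)}^2.
\end{align*}
Hence
\[
\sup_t\|U_t\|_\pi^2+\int_0^T\|DU_t\|_\pi^2\dd t\lesssim_R A_n^2:=\|\phi\|_0^2+\int_0^T\|f_t\|_{(n)}^2\dd t.
\]
The function $u^{(n)}_t=\EE\psi_t(\cdot\,;W^{(n)})$ equals $\int U_t(\cdot-\ell(y),y)\,\mathcal N(\dd y)$. Therefore $\|u^{(n)}_t\|_0\le\|U_t\|_\pi$, and by \eqref{eq:chi}, for regular $g$,
\[
\int_0^T\langle g_t,u^{(n)}_t\rangle\dd t=\int_0^T\!\!\int g_t^\sharp U_t\dd\pi\dd t\lesssim_RA_n\Big(\int_0^T\|g_t\|_{(n)}^2\dd t\Big)^{1/2}.
\]
Next let $Z_0$ have law $\pi$. Then $X_0$ is uniform and independent of $Y$, and $Z_t$ has density at most $e^R$ with respect to $\pi$. By It\^o's formula,
\[
\psi_0(X_0;W^{(n)})=U_0(Z_0)+\sqrt2\int_0^TDU_t(Z_t)\cdot\dd B_t,
\]
so this variable has second moment at most $C_RA_n^2$. Since $\psi$ is bounded and continuous in $w$, we conclude by letting $n\to\infty$ and using \eqref{eq:chibounds}.
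\end{proof}

\begin{prop}\label{prop:ito}
Let $b$ be regular and divergence free. Let $X$ solve \eqref{eq:sde} with noise $w+\sigma W$ and uniform initial law. Then for all regular $f$, with a constant independent of $b$,
\[
\EE\sup_{t\le T}\Big|\int_0^tf_s(X_s)\dd s\Big|^2\lesssim\|f\|_*^2.
\]
\end{prop}

\begin{proof}
By approximation we may assume that $f$ is smooth in time. Use the noise $W^{(n)}$. Given $Y$, the flow of $\theta$ preserves Lebesgue measure, so $\theta_T$ is uniform and independent of $Y$. As $Y$ is reversible, $(Z_{T-t})_t$ is a diffusion with generator $S-b^\sharp_{T-t}\cdot\nabla_\theta$ and initial law $\pi$. Apply It\^o's formula to $\chi_t:=\chi_{f_t}$ in both directions of time and add the results. The terms with $\partial_t$ and $b$ cancel. Since $f^\sharp=\chi-S\chi$, we get
\begin{equation}\label{eq:LZ}
\int_0^tf_s(X_s)\dd s=\int_0^t\chi_s(Z_s)\dd s+\tfrac12\big(M_t+\hat M_T-\hat M_{T-t}\big).
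\end{equation}
Here $M$ and $\hat M$ are martingales for the forward and the reversed process, both with total bracket $2\int_0^T|D\chi_s(Z_s)|^2\dd s$. Since $Z_s$ has law $\pi$, Doob's inequality gives the bound $C\int_0^T\|f_t\|_{(n)}^2\dd t$. Now let $n\to\infty$.
\end{proof}

\subsection{Stability estimates for SDEs}

\begin{lem}\label{lem:split}
There is $\sigma_H\in(0,1)$ with the following property, in which $\cM F(w):=\EE F(w+\sigma_HW)$. For each $t\le T$ there is a random path $\zeta$, whose increments on $[0,t]$, and separately on $[t,T]$, have the same law as those of $\bar\sigma_HW$, such that
\[
\EE[P(W)F(W)]=\EE[\cM P(\zeta)\,\cM F(\zeta)]
\]
for all bounded measurable functions $P$ of the increments on $[0,t]$ and $F$ of the increments on $[t,T]$.
\end{lem}

\begin{proof}
For a step function $h$ and a scalar fBm, $\operatorname{Var}\int h\dd W=c_H\int_\RR|\hat h(\tau)|^2|\tau|^{1-2H}\dd\tau$. Multiplying $h$ by the sign function amounts to taking the Hilbert transform of $\hat h$. The Hilbert transform is bounded on $L^2(|\tau|^\beta\dd\tau)$ for $|\beta|<1$, see \cite{HMW}. By stationarity of the increments, there is thus $\sigma_H\in(0,1)$ such that for all $t$ and $h$
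\[
\sigma_H^2\Big(\operatorname{Var}\int_0^th\dd W+\operatorname{Var}\int_t^Th\dd W\Big)\le\operatorname{Var}\int_0^Th\dd W.
\]
Let $\tilde W$ be the concatenation of independent fBms on $[0,t]$ and $[t,T]$. The inequality says that $\operatorname{Cov}W-\sigma_H^2\operatorname{Cov}\tilde W$ is nonnegative definite. Let $\zeta$ be a continuous centred Gaussian process with this covariance, independent of $\tilde W$. Its increments are as claimed, and $\zeta+\sigma_H\tilde W$ is an fBm. Conditioning on $\zeta$ gives the identity.
\end{proof}

\begin{cor}\label{cor:stab}
Let $b,b'\in L^2_TC^0$ with $\Lambda_T(b),\Lambda_T(b')\le R$. Let $\rho,\rho'$ be the marginals of the corresponding solutions of \eqref{eq:sde}, with $\rho_0,\rho_0'\le R$. Then, uniformly in $t\le T$,
\[
\tn{\rho}_t\lesssim_R1,\qquad\tn{\rho-\rho'}_t\lesssim_R\|\rho_0-\rho_0'\|_0+\|b-b'\|_{L^2(0,t;\cH^0)}.
\]
The first bound also holds for $b\in L^1_TC^1$.
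\end{cor}

\begin{proof}
Mollification does not increase $\Lambda_T$, and the laws converge under it. We may therefore take $b,b'$ regular, and also $t=T$. Let $\psi$ be given by \eqref{eq:psi} for the drift $b$, and let $u_0=\EE\psi_0$. The first bound follows by duality from Proposition \ref{prop:energy}, since $\langle\rho_T,\phi\rangle+\int_0^T\langle\rho_s,f_s\rangle\dd s=\langle\rho_0,u_0\rangle$.

Along the solution $X'$ with drift $b'$ we have, pathwise,
\[
\frac{\dd}{\dd s}\psi_s(X'_s)=\big(-f_s+(b_s'-b_s)\cdot\nabla\psi_s\big)(X_s').
\]
Let $P_s(W)\le Re^R$ be the density of $X'_s$ given $W$. Then
\[
\langle\rho'_T-\rho_T,\phi\rangle+\int_0^T\langle\rho'_s-\rho_s,f_s\rangle\dd s=\langle\rho'_0-\rho_0,u_0\rangle+\int_0^T\EE\langle P_s,(b_s'-b_s)\cdot\nabla\psi_s\rangle\dd s.
\]
By Lemma \ref{lem:split}, the last integrand is at most
\[
Re^R\|b'_s-b_s\|_0\,\EE\|\nabla\cM\psi_s(\bar\sigma_HW)\|_0
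\]
in absolute value. Since $\kappa\ge1$, Proposition \ref{prop:energy} bounds the $L^2_T\cH^0$ norm of $\nabla\cM\psi(w)$ by $C_R(\|\phi\|_0+\|f\|_*)$, uniformly in $w$. Duality gives the second bound.
\end{proof}

\subsection{Divergence free drifts}

\begin{proof}[Proof of Theorem \ref{thm:sde}]
\emph{Step 1: existence.} The solution $X^j$ with drift $b^j$ satisfies Definition \ref{def:energy}, with $C$ independent of $j$. Indeed, the first bound in ii holds because the flow preserves Lebesgue measure, and the second follows from \eqref{eq:obs} and Proposition \ref{prop:ito}. In particular
\[
\EE\sup_t\Big|X^j_t-\xi-W_t-\int_0^tb^{k}_s(X^j_s)\dd s\Big|^2\lesssim\|b^j-b^{k}\|_*^2.
\]
For fixed $k$ the integral is Lipschitz uniformly in $j$, so $(X^j)_j$ is tight. Conditions i and ii pass to limits in law of $(X^j,W,\hat W)$, because the law of $(W,\hat W)$ is fixed. Condition iii follows from the last display, letting $j\to\infty$ and then $k\to\infty$.

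\emph{Step 2: a chain rule.} Assume \eqref{eq:uniq}, and let $X$ be any energy solution. Let $b'$ be regular and divergence free, with flow $\Phi'$, and let $X'_t=\Phi'_{0,t}(X_0;W)$. Fix $0=t_0<\dots<t_k=T$ and smooth functions $|\phi_i|\le1$. We will prove
\begin{equation}\label{eq:fdd}
\Big|\EE\prod_{i=1}^k\phi_i(X_{t_i})-\EE\prod_{i=1}^k\phi_i(X'_{t_i})\Big|\lesssim\|b-b'\|_{L^p_TB^\alpha_{p,p}},
\end{equation}
with a constant independent of $b'$. This determines the law of $X$.

For $t\in J_l=[t_{l-1},t_l]$ let $\psi^l_t(x;w)=\prod_{i\ge l}\phi_i(\Phi'_{t,t_i}(x;w))$, and let $\Xi_l=\prod_{i<l}\phi_i(X_{t_i})$. The difference in \eqref{eq:fdd} is the telescoping sum
\[
\sum_l\EE[\Xi_l\Delta_l],\qquad\Delta_l:=\psi^l_{t_l}(X_{t_l})-\psi^l_{t_{l-1}}(X_{t_{l-1}}).
\]
Fix $l$ and drop it from the notation. We claim that, if $b^j$ are mollifications of $b$, then
\begin{equation}\label{eq:chain}
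\Delta=\lim_{j\to\infty}\int_J\big((b^j_t-b'_t)\cdot\nabla\psi_t\big)(X_t)\dd t\quad\text{in }L^1(\Omega).
\end{equation}
Choose $\eps\in(0,1)$ such that $L^p_TB^\alpha_{p,p}\subset\mathcal F:=L^2_T\cH^{-(1-\eps)\kappa}$. Let $\mathcal D_m$ be the $m$-th dyadic partition of $J$, and write $I_{s,t}=I_t-I_s$. Split $f\in\mathcal F$ at frequency $2^{m/(2\kappa)}$. Apply the first bound in Definition \ref{def:energy}.ii to the square of the low frequency part, and the second bound to the rest, on each interval. This gives
\begin{equation}\label{eq:qv}
\EE\sum_{[s,t]\in\mathcal D_m}|I_{s,t}(f)|^2\lesssim2^{-\eps m}\|f\|_{\mathcal F}^2.
\end{equation}
Let $\theta=X-W=X_0+I(b)$ and $\tilde\psi_t=\psi_t(\cdot+W_t)$. Then $\partial_t\tilde\psi=-b'_t(\cdot+W_t)\cdot\nabla\tilde\psi$, and all spatial derivatives of $\tilde\psi$ and $\partial_t\tilde\psi$ have deterministic bounds. Set
\[
R_m(f)=\sum_{[s,t]\in\mathcal D_m}\nabla\tilde\psi_s(\theta_s)\cdot I_{s,t}(f).
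\]
By \eqref{eq:qv} and Cauchy--Schwarz, $\EE|R_{m+1}(f)-R_m(f)|\lesssim_{b,b'}2^{-\eps m}\|f\|_{\mathcal F}$. So $R_m$ converges to a bounded operator $R\colon\mathcal F\to L^1(\Omega)$. For regular $f$ we have $R(f)=\int_J(f_t\cdot\nabla\psi_t)(X_t)\dd t$. Taylor's formula along $\mathcal D_m$ and \eqref{eq:qv} give $\Delta=R(b)-R(b')$, which proves \eqref{eq:chain}.

\emph{Step 3: uniqueness.} For $t\in J$ let $P_t(W)$ be the density of the signed measure $A\mapsto\EE[\Xi\mathbf 1_A(X_t)|W]$. By Definition \ref{def:energy} it is bounded by $C$ and depends only on $W|_{[0,t]}$. By Lemma \ref{lem:split}, with $g=b^j-b'$,
\begin{equation}\label{eq:flux}
\EE\big[\Xi\,(g_t\cdot\nabla\psi_t)(X_t)\big]=\EE\big\langle\cM P_t(\zeta),g_t\cdot\nabla\cM\psi_t(\zeta)\big\rangle.
\end{equation}
For regular $f$ we have
\begin{align*}
\int_J\langle\cM P_t(\bar\sigma_HW'),f_t\rangle\dd t&=\EE\Big[\Xi\int_Jf_t(X_t)\dd t\,\Big|\,W'\Big],\\
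\int_J\langle\cM\psi_t(w),f_t\rangle\dd t&=\EE\Big[\prod_{i\ge l}\phi_i(X''_{t_i})\int_Jf_t(X''_t)\dd t\Big].
\end{align*}
Here $X''$ has drift $b'$, noise $w+\sigma_HW$ and uniform initial law. The first identity follows from \eqref{eq:obs}, and the second holds because $\Phi'$ preserves Lebesgue measure. By Definition \ref{def:energy}.ii, Proposition \ref{prop:ito} and duality, both $\cM P(\bar\sigma_HW')$ and $\cM\psi(\bar\sigma_HW')$ are almost surely bounded in $L^2(J;\cH^\kappa)$ by a constant independent of $b'$.

Let $M_t$ be the sum of their $\cH^\kappa$ norms at time $t$. By Lemma \ref{lem:tri}, the quantity \eqref{eq:flux} is at most $C\|g_t\|_{B^\alpha_{p,p}}\EE[M_t^2]^{1-1/p}$ in absolute value. H\"older's inequality in time and \eqref{eq:chain} now give \eqref{eq:fdd}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Well-posedness of the DDSDE}

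\begin{proof}[Proof of Theorem \ref{thm:ddsde}]
\emph{Step 1: stability and uniqueness.} Fix $R\ge\|\rho_0\|_{L^\infty}$. Consider two solutions on $[0,\tau]\subset[0,T]$, with kernels $K^i$, initial densities $\rho_0^i\le R$ and drifts $b^i=K^i\ast\rho^i$, such that $\Lambda_\tau(b^i)\le R$. Since $\langle k\rangle^{-\kappa}\hat K(k)\to0$ as $|k|\to\infty$, for each $\eps>0$ we have
\[
\|K^1\ast g\|_0\le(\eps+\|K^1-K\|_\cK)\|g\|_\kappa+C_\eps\|g\|_0.
\]
Insert $b^1-b^2=K^1\ast(\rho^1-\rho^2)+(K^1-K^2)\ast\rho^2$ in Corollary \ref{cor:stab}. If $\|K^1-K\|_\cK\le r$, and $r$ and $\eps$ are small in terms of $R$, the $\cH^\kappa$ norm of $\rho^1-\rho^2$ can be absorbed. Gr\"onwall's lemma then gives, with $C=C(K,R)$,
\begin{equation}\label{eq:nl}
\tn{\rho^1-\rho^2}_\tau\le C\big(\|\rho^1_0-\rho^2_0\|_0+\|K^1-K^2\|_\cK\big).
\end{equation}
A translate of a solution is a solution. If $\rho_0^1=\rho_0$, we deduce that $\tn{\rho^1(\cdot+h)-\rho^1}_\tau\lesssim|h|$, and hence
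\begin{equation}\label{eq:reg}
\|\rho^1\|_{L^2(0,\tau;\cH^{\kappa+1})}+\|b^1\|_{L^2(0,\tau;C^1)}\lesssim1.
\end{equation}
Every solution has $\Lambda_T(K\ast\rho)<\infty$, so the above applies with a suitable $R$. By \eqref{eq:nl} its marginals are uniquely determined, and by \eqref{eq:reg} its drift is Lipschitz. This proves that it is strong and unique. For solutions with the same $(\xi,W)$, estimates \eqref{eq:nl} and \eqref{eq:reg} also give
\begin{equation}\label{eq:nl2}
\|b^1-b^2\|_{L^2(0,\tau;C^0)}+\|\div(b^1-b^2)\|_{L^2(0,\tau;C^0)}+\sup_{t\le\tau}|X^1_t-X^2_t|\lesssim\|K^1-K^2\|_\cK.
\end{equation}

\emph{Step 2: existence.} Let $K^j\to K$ in $\cK$ be smooth kernels. The corresponding equations have global solutions \cite{CDFM}, with regular drifts $b^j$. Suppose that $\sup_j\Lambda_T(b^j)<\infty$. By \eqref{eq:nl} and \eqref{eq:nl2} the solutions then form a Cauchy sequence, and the limit is a solution on $[0,T]$.

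If $\div K\ge-C$ and the $K^j$ are mollifications of $K$, then $\Lambda_T(b^j)\le CT$. In general, as long as $t\le1$ and $\Lambda_t(b^j)\le R$, Corollary \ref{cor:stab} gives $\Lambda_t(b^j)\le t^{1/2}\|K^j\|_\cK\tn{\rho^j}_t\lesssim_Rt^{1/2}$. By continuity in $t$, we get $\sup_j\Lambda_T(b^j)\le R$ for small $T$.

\emph{Step 3: nearby kernels.} Given a solution on $[0,T]$, take $R\ge\Lambda_T(K\ast\rho)+1$. Let $K'$ be smooth, with $\|K'-K\|_\cK<r$. As long as $\Lambda_\tau(b')\le R$, estimate \eqref{eq:nl2} gives $\Lambda_\tau(b')\le R-1+Cr$. For small $r$ it follows that $\Lambda_T(b')\le R$. By Step 2, every kernel in this ball has a solution on $[0,T]$, and \eqref{eq:nl}--\eqref{eq:nl2} pass to the limit.
\end{proof}

\subsection{Additive functionals of the particle system}\label{subsec:add}
Fix $N\ge2$ and a smooth kernel $K$. Let $\rho$ be given by \eqref{eq:ddsde}, and suppose that
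\[
\|K\|_\cK+\|\log\rho_0\|_{W^{1,\infty}}+\|\beta\|_{L^2(0,T)}\le L,\qquad\text{where }\beta_t:=1+\|\rho_t\|_{\kappa+1}.
\]
In this subsection constants depend only on $L,T,H,d$.

Replace the noises in \eqref{eq:ddsde} and \eqref{eq:ips} by independent copies of $W^{(n)}$. Denote the new mean field marginals by $\tilde\rho$, and let $\tilde b=K\ast\tilde\rho$. Since $K$ is smooth, Gr\"onwall's lemma shows that as $n\to\infty$ the solutions converge jointly in law to the original ones, and that $\tilde b\to K\ast\rho$ uniformly together with all spatial derivatives. We always take $n$ large, depending on $K$ and $N$. Then
\[
\|\tilde b_t\|_{C^1}+\|\div\tilde b_t\|_{C^1}\lesssim\beta_t.
\]
Let $\nu_t=q_t\pi$ be the law at time $t$ of the lift of the mean field solution.

\begin{lem}\label{lem:q}
We have $|\log q_t|+|\nabla_\theta\log q_t|\lesssim1$ and $|D\log q_t|\lesssim h(t)$, where
\[
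h(t)=1+\omega(t)+\int_0^t\beta_{t-r}\,\omega(r)\dd r,\qquad\|h\|_{L^2(0,T)}\lesssim1.
\]
\end{lem}

\begin{proof}
Solve the continuity equation for $\theta$ given $Y$, and use the reversibility of $Y$. This gives
\[
q_t(\theta,y)=\EE\Big[\rho_0(\hat x_t)\exp\Big(-\int_0^t\div\tilde b_{t-r}(\hat x_r)\dd r\Big)\Big],
\]
where $\hat x_r=\theta+\ell(Y^y_r)-\int_0^r\tilde b_{t-s}(\hat x_s)\dd s$. By Gr\"onwall's lemma and \eqref{eq:omega}, $|\nabla_\theta\hat x_r|\lesssim1$ and $|D\hat x_r|\lesssim\omega(r)+h(t)$. The three bounds therefore hold for the positive expression inside the expectation, and hence for $q_t$. The bound on $h$ is Young's inequality.
\end{proof}

Let $\nu^N_t=\nu_t^{\otimes N}$. On $E^N$, the gradient $D$ acts on all particles. We say that a function $g$ on $E^N$ is \emph{represented} by $(g_0,g_1)$ at time $t$ if
\[
\int Gg\dd\nu^N_t=\int(Gg_0+DG\cdot g_1)\dd\nu^N_t\quad\text{for all regular }G.
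\]
We use the same word on $E$. If $g,g_0,g_1$ depend on time and this holds for all $t>0$, we set
\[
[g]=\int_0^T\|g_0\|_{L^2(\nu^N_t)}\dd t+\Big(\int_0^T\|g_1\|_{L^2(\nu^N_t)}^2\dd t\Big)^{1/2}.
\]

For smooth $f$ on $\TT^d$, apply \eqref{eq:chi} to $Gq_t$. It shows that $f^\sharp-\langle f,\tilde\rho_t\rangle$ is represented by
\[
A_0f=\chi_f+D\chi_f\cdot D\log q_t-\langle f,\tilde\rho_t\rangle,\qquad A_1f=D\chi_f.
\]
Taking $G=1$ shows that $A_0f$ has mean zero under $\nu_t$. By Lemma \ref{lem:q} and \eqref{eq:chibounds},
\begin{equation}\label{eq:A}
\frac{\|A_0f\|_{L^2(\nu_t)}}{h(t)}+\|A_1f\|_{L^2(\nu_t)}\lesssim\|f\|_{(n)},\qquad
\frac{\|A_0f\|_{L^\infty}}{h(t)}+\|A_1f\|_{L^\infty}\lesssim\|f\|_{C^1}.
\end{equation}
Write $x=x(z)$ and $x'=x(z')$. As a function of $z'$,
\[
k(z,z')=K(x-x')-\tilde b_t(x)
\]
is then represented by the pair $k_\iota(z,z')=A_\iota[K(x-\cdot)](z')$, $\iota=0,1$.

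More generally, suppose that $V(z,\cdot)$ is represented by $(V_0(z,\cdot),V_1(z,\cdot))$ for each $z$. Then the pair sum $\Sigma=\frac1{N-1}\sum_{i\ne j}V(z_i,z_j)$ is represented by
\begin{equation}\label{eq:pair}
\Sigma_0=\frac1{N-1}\sum_{i\ne j}V_0(z_i,z_j),\qquad
\Sigma_1=\Big(\frac1{N-1}\sum_{i:\,i\ne j}V_1(z_i,z_j)\Big)_{j\le N}.
\end{equation}

Finally, split $K=K^{\rm lo}+K^{\rm hi}$, where $K^{\rm lo}$ contains the Fourier modes of modulus at most $N^{1/(8\kappa+16+4d)}$. Then $\|K^{\rm lo}\|_{C^2}\lesssim N^{1/8}$. We put
\[
\eps_N=N^{-1}+\|K^{\rm hi}\|_\cK.
\]
The next proposition is the key estimate. It controls additive functionals of the interacting system by norms computed under the product measure.

\begin{prop}\label{prop:key}
Let $\mathbf Z=(Z^1,\dots,Z^N)$ be the lifted particle system. There are $C,\vartheta>0$ such that, for every regular scalar or $\RR^d$-valued $g$ on $[0,T]\times E^N$, every representation of $g$ and every $\delta>0$,
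\[
\PP\Big(\sup_{t\le T}\Big|\int_0^tg_s(\mathbf Z_s)\dd s\Big|>2\delta\Big)\le C\Big(\frac{[g]}\delta+\eps_N\Big)^\vartheta.
\]
\end{prop}

\begin{proof}
\emph{Step 1: the backward equation.} Let $\cA_t$ be the generator of $N$ independent lifted mean field solutions. The generator of $\mathbf Z$ is $\cA_t+\sum_ig^i\cdot\nabla_{\theta_i}$, where
\begin{equation}\label{eq:gi}
g^i=\frac1{N-1}\sum_{j:\,j\ne i}k(z_i,z_j).
\end{equation}
Let $a$ be a variable in the target space of $g$. Choose a regular function $\Upsilon(a)$ which vanishes for $|a|\le\delta$ and is positive elsewhere. Choose also $\varphi\in C_c^\infty(\{|a|<\delta\})$ with $\int\varphi^2=1$ and $\int|\nabla\varphi|^2\lesssim\delta^{-2}$. For $\lambda>0$ define
\[
F_t(\mathbf z,a)=1-\EE\Big[\exp\Big(-\lambda\int_t^T\Upsilon\Big(a+\int_t^rg_s(\mathbf Z_s)\dd s\Big)\dd r\Big)\,\Big|\,\mathbf Z_t=\mathbf z\Big].
\]
Then $F$ is regular, $0\le F\le1$ and $F_T=0$. By the Feynman--Kac formula, $F$ solves the homogeneous backward equation for $|a|<\delta$. There we therefore have
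\begin{equation}\label{eq:square}
\Big(\partial_t+\cA_t+\sum_ig^i\cdot\nabla_{\theta_i}+g\cdot\nabla_a\Big)F^2=2|DF|^2.
\end{equation}
Let $Q_t=\nu^N_t\otimes\varphi^2\dd a$ and $M(t)=\int F_t^2\dd Q_t$. The law of $\mathbf Z_0$ is $\nu_0^N$. As $\lambda\to\infty$, the integral $\int F_0\dd Q_0$ increases to
\[
\int\PP\Big(\sup_t\Big|a+\int_0^tg_s(\mathbf Z_s)\dd s\Big|>\delta\Big)\varphi(a)^2\dd a,
\]
which dominates the probability in the statement. Since $\int F_0\dd Q_0\le M(0)^{1/2}$, it suffices to bound $M(0)$ uniformly in $\lambda$.

\emph{Step 2: the energy inequality.} By It\^o's formula for the independent system, $M'=\int(\partial_t+\cA_t)F^2\dd Q_t$. Insert \eqref{eq:square}, and integrate by parts in $\theta_i$ and $a$. We obtain
\begin{equation}\label{eq:M}
M'=2\int|DF|^2\dd Q_t+\int F^2\Sigma\dd Q_t+\iint F^2g\cdot\nabla(\varphi^2)\dd\nu^N_t\dd a,
\end{equation}
where $\Sigma$ is the pair sum of
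\[
V(z,z')=q_t(z)^{-1}\div_\theta\big(q_t(z)k(z,z')\big).
\]
Define $V_0$ and $V_1$ by the same formula, with $k_0$ and $k_1$ in place of $k$. Explicitly,
\begin{equation}\label{eq:V}
V_\iota(z,z')=A_\iota[(\div K)(x-\cdot)](z')+\nabla_\theta\log q_t(z)\cdot k_\iota(z,z').
\end{equation}
They represent $V(z,\cdot)$. Both have $\nu_t$-mean zero in $z$, being divergences, and $V_0$ also has mean zero in $z'$. By \eqref{eq:pair},
\[
\Big|\int F^2\Sigma\dd Q_t\Big|\le\int|DF|^2\dd Q_t+\int F^2\Theta\dd Q_t,\qquad\Theta:=|\Sigma_0|+|\Sigma_1|^2.
\]
In the same way, since $0\le F\le1$, the last term in \eqref{eq:M} is bounded in absolute value by
\[
\int|DF|^2\dd Q_t+C\delta^{-1}\|g_0\|_{L^2(\nu_t^N)}+C\delta^{-2}\|g_1\|_{L^2(\nu_t^N)}^2.
\]
We may assume that $\eps:=[g]/\delta+\eps_N\le1$. The Dirichlet forms cancel, and $M(T)=0$. Hence
\begin{equation}\label{eq:M2}
M(t)\lesssim\eps+\int_t^T\!\!\int F_s^2\,\Theta_s\dd Q_s\dd s.
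\end{equation}

\emph{Step 3: Osgood's lemma.} With $q$ held fixed, formula \eqref{eq:V} is linear in $K$, and the centring properties hold for each of $K^{\rm lo}$ and $K^{\rm hi}$. Thus $\Theta\le2\Theta^{\rm lo}+2\Theta^{\rm hi}$. For large $n$, estimates \eqref{eq:chibounds} and \eqref{eq:A} give
\[
\|V_1^{\rm hi}\|_{L^2(\nu_t^2)}\lesssim\|K^{\rm hi}\|_\cK,\qquad\|V_1^{\rm lo}\|_{L^2(\nu_t^2)}\lesssim1,\qquad\|V_1^{\rm lo}\|_{L^\infty}\lesssim N^{1/8}.
\]
The same bounds hold for $V_0/h(t)$. By Lemma \ref{lem:U},
\[
\|\Theta^{\rm hi}\|_{L^1(\nu^N_t)}\lesssim h(t)\eps_N,\qquad
\|\Theta^{\rm lo}\|_{L^r(\nu^N_t)}\lesssim h(t)\,r\quad\text{for }2\le r\le3\sqrt N.
\]
Since $F\le1$, H\"older's inequality yields
\[
\int F^2\Theta\dd Q_t\lesssim h(t)\big(\eps_N+rM(t)^{1-1/r}\big).
\]
Put $\bar M=M+\eps\in[1/N,2]$ and choose $r=3-\log\bar M(t)$. This value lies in $[2,3\sqrt N]$, and $\bar M^{-1/r}\le e$. So \eqref{eq:M2} becomes
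\[
\bar M(t)\le C\eps+C\int_t^Th(s)\,\bar M(s)\big(3-\log\bar M(s)\big)\dd s.
\]
Osgood's lemma \cite[Lemma 3.4]{BCD} gives $\bar M(0)\lesssim\eps^{2\vartheta}$, where $2\vartheta=\exp(-C\int_0^Th)$ is bounded below in terms of $L$.
\end{proof}

\subsection{The mean field limit}

\begin{proof}[Proof of Theorem \ref{thm:mf}]
We first reduce to smooth kernels. Fix a large $N$ and take the approximating kernels of Definition \ref{def:ips}. By Theorem \ref{thm:ddsde}.ii, their mean field solutions are continuous functions of $(\xi,W)$ which converge uniformly. Hence the random variables in \eqref{eq:rate} and in Theorem \ref{thm:clt} converge in law along the approximation. By a diagonal choice, we may assume in both theorems that each $K_N$ is smooth.

By Theorem \ref{thm:ddsde}.ii, Section \ref{subsec:add} applies to $K_N$ for all large $N$, with $L$ independent of $N$. Since $K_N\to K$ in $\cK$, we have $\eps_N\to0$. The function $g^1$ in \eqref{eq:gi} is represented by
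\[
g_0=\frac1{N-1}\sum_{j\ge2}k_0(z_1,z_j),\qquad g_1=\frac1{N-1}\big(0,k_1(z_1,z_2),\dots,k_1(z_1,z_N)\big).
\]
The terms of $g_0$ are orthogonal, so $[g^1]\lesssim N^{-1/2}$ by \eqref{eq:A}. For the noise $W^{(n)}$ we have
\[
X^{1,N}_t-\bar X^{1,N}_t=\int_0^t\big(\tilde b_s(X^{1,N}_s)-\tilde b_s(\bar X^{1,N}_s)\big)\dd s+\int_0^tg^1_s(\mathbf Z_s)\dd s.
\]
Gr\"onwall's lemma and Proposition \ref{prop:key} give
\[
\PP\Big(\sup_{t\le T}|X^{1,N}_t-\bar X^{1,N}_t|>RN^{-1/2}\Big)\le C(R^{-1}+\eps_N)^\vartheta.
\]
The event is open, so the bound survives the limit $n\to\infty$. This proves \eqref{eq:rate}. The remaining claims follow from Theorem \ref{thm:ddsde}.ii and exchangeability.
\end{proof}

\section{Refined results}\label{sec:refined}

\subsection{Gaussian fluctuations}
Let $X$ solve \eqref{eq:ddsde} on $[0,T]$, so that $b=K\ast\rho\in L^2_TC^1$. For regular $\phi,f$ let $\psi$ be given by \eqref{eq:psi}, and set
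\[
\cT(\phi,f)_t=\EE\big[\nabla\psi_t(X_t;W)\cdot K(X_t-\cdot\,)\big]\in\cH^{-\kappa}.
\]
We show below that $f\mapsto\cT(\phi,f)$ extends continuously to $L^2_T\cH^{-\kappa}$, where it has a unique fixed point $f^\phi$. We also show that $f\mapsto\int_0^Tf_t(X_t)\dd t$ extends continuously from this space to $L^2(\Omega)$. We can then define
\begin{equation}\label{eq:Gamma}
\Gamma_{T,\phi}=\phi(X_T)+\int_0^Tf^\phi_t(X_t)\dd t.
\end{equation}
The variable $\Gamma_{t,\phi}$ is defined in the same way on $[0,t]$.

\begin{proof}[Proof of Theorem \ref{thm:clt}]
As before, we may assume that each $K_N$ is smooth. Let $\Gamma^i$ be the copy of $\Gamma_{T,\phi}-\EE\Gamma_{T,\phi}$ built from $(\xi^i,W^i)$. By the classical central limit theorem, it suffices to prove that
\begin{equation}\label{eq:goal}
\langle\eta^N_T,\phi\rangle-N^{-1/2}\sum_i\Gamma^i\to0\quad\text{in probability},
\end{equation}
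since the same argument applies at earlier times. Define $\bar\eta^N$ like $\eta^N$, with $\bar X^{i,N}$ in place of $X^{i,N}$. Write $\eta^N[f]=\int_0^T\langle\eta^N_t,f_t\rangle\dd t$, and let $\cT_N$ be the operator $\cT$ for the kernel $K_N$.

\emph{Step 1: the fixed point.} The sequence $\rho^N$ is bounded in $L^2_T\cH^{\kappa+1}$ and converges to $\rho$ in $L^2_T\cH^\kappa$. Approximating $K$ by smooth kernels, we see that $K_N\ast\rho^N\to b$ in $L^2_TC^1$. So the flows converge in $C^1$, and for regular $\phi,f$
\begin{equation}\label{eq:TN}
\|\cT_N(\phi,f)-\cT(\phi,f)\|_*\to0.
\end{equation}
Proposition \ref{prop:energy}, applied to $\bar X^{1,N}$, gives in the limit
\begin{equation}\label{eq:L2}
\EE\Big|\int_0^Tf_t(X_t)\dd t\Big|^2\lesssim\|f\|_*^2.
\end{equation}

Now take $\phi=0$ and the kernel $K_N$. Let $P_t$ be the density of $\bar X^{1,N}_t$ given $W^1$. It is bounded in $W^{1,\infty}$ by a constant, as in Lemma \ref{lem:q}. We have
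\[
\cT_N(0,f)_t=\int K_N(x-\cdot)\cdot J_t(x)\dd x,\qquad J_t=\EE[P_t\nabla\psi_t]=\EE[\cM P_t(\zeta)\nabla\cM\psi_t(\zeta)].
\]
Let $\mathsf e_f(t)=\int_t^T\|f_s\|_{-\kappa}^2\dd s$. Proposition \ref{prop:energy} on $[t,T]$ gives
\[
\|J_t\|_{-1}^2+\int_t^T\|J_s\|_0^2\dd s\lesssim\mathsf e_f(t).
\]
Since $\{K_N\}$ is precompact in $\cK$, for each $\eps>0$ we have $\|\cT_N(0,f)_t\|_{-\kappa}\le\eps\|J_t\|_0+C_\eps\|J_t\|_{-1}$, uniformly in $N$. Choosing $\eps$ small and using \eqref{eq:TN}, we get
\[
\mathsf e_{\cT(0,f)}(t)\le\tfrac14\mathsf e_f(t)+C\int_t^T\mathsf e_f(s)\dd s.
\]
For large $\lambda$, the affine map $\cT(\phi,\cdot)$ is thus a contraction for the norm $\sup_te^{\lambda t}\mathsf e_f(t)^{1/2}$, which is equivalent to $\|f\|_*$. This defines $f^\phi$.

\emph{Step 2: an a priori bound.} For regular $f$, let $g=N^{-1/2}\sum_j(f^\sharp(z_j)-\langle f,\tilde\rho\rangle)$. By \eqref{eq:A}, $[g]^2\lesssim\int_0^T\|f_t\|_{(n)}^2\dd t$. Proposition \ref{prop:key} and the limit $n\to\infty$ give
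\begin{equation}\label{eq:apriori}
\PP\big(|\eta^N[f]|>\delta\big)\lesssim\big(\|f\|_*/\delta+\eps_N\big)^\vartheta.
\end{equation}

\emph{Step 3: linearisation.} We claim that for fixed regular $\phi,f$,
\begin{equation}\label{eq:lin}
\mathcal R_N:=\langle\eta^N_T-\bar\eta^N_T,\phi\rangle+\eta^N[f-\cT_N(\phi,f)]-\bar\eta^N[f]\to0\quad\text{in probability.}
\end{equation}
Define all these objects with the noise $W^{(n)}$. For fixed $N$, the resulting $\mathcal R_N$ converges in law to the original one as $n\to\infty$. Let $U$ solve \eqref{eq:back} with drift $\tilde b$. Then $|\nabla_\theta U|\lesssim1$, and by the Markov property of the lift
\[
\int\nabla_\theta U_t(z)\cdot k(z,z')\,\nu_t(\dd z)=\cT_N(\phi,f)_t(x')-\langle\cT_N(\phi,f)_t,\tilde\rho_t\rangle.
\]
Let $\Sigma'$ be the pair sum of the function obtained by subtracting this mean from $\nabla_\theta U_t(z)\cdot k(z,z')$. Let $\bar Z^i$ be the lift of $\bar X^{i,N}$. Applying It\^o's formula to $U_t(Z^i_t)-U_t(\bar Z^i_t)$ and summing over $i$, we find
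\begin{equation}\label{eq:R}
\mathcal R_N=\frac1{\sqrt N}\int_0^T\Sigma'_t(\mathbf Z_t)\dd t+\sqrt{\frac2N}\sum_i\int_0^T\big(DU_t(Z^i_t)-DU_t(\bar Z^i_t)\big)\cdot\dd B^i_t.
\end{equation}
The sum $\Sigma'$ is represented as in \eqref{eq:pair}, with $V_\iota$ equal to $\nabla_\theta U_t(z)\cdot k_\iota(z,z')$ minus its mean in $z$. By \eqref{eq:A} and Lemma \ref{lem:U} with $r=2$, we have $[\Sigma']\lesssim1$. By Proposition \ref{prop:key}, the first term in \eqref{eq:R} tends to zero in probability as $N\to\infty$, uniformly in large $n$.

For the second term, let
\[
\varpi(r)=(r\wedge1)+\sup_N\sup_{|v|\le r}\|K_N(\cdot+v)-K_N\|_{-\kappa}.
\]
This is a bounded subadditive modulus of continuity. For large $n$ we have $|\nabla\tilde b_t(x)-\nabla\tilde b_t(x')|\lesssim\beta_t\varpi(|x-x'|)$. Let $x_r$ and $x'_r$ be the solutions with drift $\tilde b$ whose lifts start from $(\theta,y)$ and $(\theta',y)$ at time $t$. Then
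\[
Dx_r=D\ell(Y^y_{r-t})+\int_t^r\nabla\tilde b_s(x_s)Dx_s\dd s.
\]
Put $\tilde h(t)=\omega(T-t)+\int_t^T\beta_s\,\omega(s-t)\dd s$, which is bounded in $L^2(0,T)$. Gr\"onwall's lemma gives
\[
|x_r-x'_r|\lesssim|\theta-\theta'|,\qquad|Dx_r|\lesssim\omega(r-t)+\tilde h(t),\qquad|Dx_r-Dx_r'|\lesssim\tilde h(t)\varpi(|\theta-\theta'|).
\]
Since $U_t=\EE[\phi(x_T)+\int_t^Tf_r(x_r)\dd r]$, it follows that
\[
|DU_t(\theta,y)-DU_t(\theta',y)|\lesssim\tilde h(t)\varpi(|\theta-\theta'|).
\]
The lifts $Z^i$ and $\bar Z^i$ have the same $y$-component, and the martingales in \eqref{eq:R} are orthogonal. So the second term has second moment at most $C\,\EE\big[\varpi(\sup_t|X^{1,N}_t-\bar X^{1,N}_t|)^2\big]$. By Theorem \ref{thm:mf} this tends to zero as $n\to\infty$ and then $N\to\infty$, which proves \eqref{eq:lin}.

\emph{Step 4: conclusion.} Let $f$ be regular, with $\|f-f^\phi\|_*\le\eps$. By Step 1, $\limsup_N\|f-\cT_N(\phi,f)\|_*\lesssim\eps$. By \eqref{eq:apriori} and \eqref{eq:lin},
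\[
\limsup_N\PP\big(|\langle\eta^N_T,\phi\rangle-\langle\bar\eta^N_T,\phi\rangle-\bar\eta^N[f]|>2\delta\big)\lesssim(\eps/\delta)^\vartheta.
\]
The variable $\langle\bar\eta^N_T,\phi\rangle+\bar\eta^N[f]-N^{-1/2}\sum_i\Gamma^i$ is a normalised sum of centred i.i.d.\ variables. By Theorem \ref{thm:ddsde}.ii and \eqref{eq:L2}, its $L^2(\Omega)$ norm is at most $C\eps+o(1)$. Letting $\eps\to0$ proves \eqref{eq:goal}.
\end{proof}

\subsection{Optimality}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
For a scalar fBm and $\lambda\ge1$, let $J(\lambda)=\lambda^\kappa\int_0^Te^{\mathrm i\lambda W_s}\dd s$. Then
\[
\EE|J(\lambda)|^2=\lambda^{1/H}\int_0^T\!\!\int_0^Te^{-\lambda^2|t-s|^{2H}/2}\dd s\dd t\asymp1,\qquad\EE|J(\lambda)|^4\lesssim1.
\]
To see the second bound, use \eqref{eq:LZ} with $b=0$ and $f(x)=e^{\mathrm i\lambda x}$; periodicity plays no role when $b=0$. The variable $\ell(Y^y_t)$ has variance $v_n(2t)/2$, so by \eqref{eq:omega}
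\[
|\chi_f|+|D\chi_f|\le\int_0^\infty(1+\lambda\omega(t))\,e^{-t-\lambda^2v_n(2t)/4}\dd t.
\]
The limit of the right hand side as $n\to\infty$ is $O(\lambda^{-\kappa})$. The Burkholder--Davis--Gundy inequality then gives the bound.

In the setting of the proposition $\rho_t\equiv1$ and $\bar X^i=\xi^i+W^i$. The first coordinates of the particles have no drift. Below, $\xi^l$ and $W^l$ denote first coordinates. The second coordinate of $X^{1,N}_T-\bar X^1_T$ equals
\[
I=\operatorname{Re}\sum_ja_je^{\mathrm i2^j\xi^1}G_j,\qquad
G_j=\frac1{N-1}\sum_{l\ge2}e^{-\mathrm i2^j\xi^l}\,2^{j\kappa}\int_0^Te^{\mathrm i2^j(W^1_s-W^l_s)}\dd s.
\]
Given the noises, the terms of $G_j$ are independent and centred. Since $(W^1-W^l)/\sqrt2$ is an fBm, we get $\EE|G_j|^2\asymp N^{-1}$ and $\EE|G_j|^4\lesssim N^{-2}$. Given the $G_j$, the variable $I$ is a lacunary trigonometric polynomial in $\xi^1$, so its $L^4$ and $L^2$ norms are comparable \cite[Chapter V]{Zyg}. Hence
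\[
\EE I^2\asymp\frac{\|a\|_{\ell^2}^2}N,\qquad\EE I^4\lesssim\EE\Big(\sum_ja_j^2|G_j|^2\Big)^2\lesssim\frac{\|a\|_{\ell^2}^4}{N^2}.
\]
The Paley--Zygmund inequality concludes the proof.
\end{proof}

\appendix
\section{Some useful lemmas}\label{app}

\begin{lem}\label{lem:U}
Let $z_1,\dots,z_N$ be i.i.d.\ with law $\nu$. Let $V_0$ be real valued and let $V_1$ take values in a Euclidean space. Suppose that both are bounded and have $\nu$-mean zero in the first variable, and that $V_0$ has mean zero in the second variable as well. Put $s_r(V)=\|V\|_{L^2(\nu\otimes\nu)}+(r/N)^{1/4}\|V\|_{L^\infty}$. Then the sums \eqref{eq:pair} satisfy, with universal constants,
\[
\|\Sigma_0\|_{L^r}\lesssim r\,s_r(V_0),\qquad\|\Sigma_1\|_{L^r}\lesssim\sqrt r\,s_r(V_1)\qquad\forall\,r\ge2.
\]
For $r=2$ the $L^\infty$ norms can be omitted.
\end{lem}

\begin{proof}
The case $r=2$ follows from orthogonality. In general we use the decoupling inequality \cite[Theorem 3.1.1]{dlPG}. It bounds the $L^r$ norm of a vector valued sum $\sum_{i\ne j}f_{ij}(z_i,z_j)$ by a universal constant times that of $\sum_{i\ne j}f_{ij}(z_i,z_j')$, where $(z'_j)$ is an independent copy of $(z_j)$. We also use the Marcinkiewicz--Zygmund inequality
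\[
\Big\|\sum_i\xi_i\Big\|_{L^r}\lesssim\sqrt r\,\Big\|\Big(\sum_i|\xi_i|^2\Big)^{1/2}\Big\|_{L^r}
\]
for independent centred variables in a Hilbert space. After decoupling, apply it to $\Sigma_1$ in the variables $z_i$. Apply it to $\Sigma_0$ first in the $z'_j$ and then in the $z_i$. This gives
\[
\|\Sigma_1\|_{L^r}\lesssim\sqrt r\,\|Q(V_1)\|_{L^{r/2}}^{1/2},\qquad\|\Sigma_0\|_{L^r}\lesssim r\,\|Q(V_0)\|_{L^{r/2}}^{1/2},
\]
where $Q(V)=(N-1)^{-2}\sum_{i\ne j}|V(z_i,z_j')|^2$. The mean of $Q(V)$ is at most $2\|V\|_{L^2}^2$. Changing one of its $2N$ arguments changes it by at most $\|V\|_{L^\infty}^2/(N-1)$. By McDiarmid's inequality, $\|Q(V)\|_{L^{r/2}}\lesssim s_r(V)^2$.
\end{proof}

\begin{lem}\label{lem:tri}
Assume \eqref{eq:uniq}. Let $g$ be smooth and divergence free, and let $u,v\in\cH^\kappa$ with $|u|,|v|\le1$. Then, with $M=\|u\|_\kappa+\|v\|_\kappa$,
\[
|\langle v,g\cdot\nabla u\rangle|\lesssim\|g\|_{B^\alpha_{p,p}}M^{2-2/p}.
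\]
\end{lem}

\begin{proof}
Expand $u$ and $v$ in Littlewood--Paley blocks $u_i$ and $v_j$. The form is antisymmetric in $(u,v)$, so it suffices to bound the sum of $|\langle v_j,g\cdot\nabla u_i\rangle|$ over $i\le j$. Only frequencies of $g$ of size $O(2^j)$ contribute. As $\alpha<0$, this part of $g$ has $L^p$ norm at most $C2^{-j\alpha}\|g\|_{B^\alpha_{p,p}}$. Moreover $\|v_j\|_{L^2}\lesssim M2^{-j\kappa}$. If $1/r=1/2-1/p$, interpolation between $L^2$ and $L^\infty$ gives $\|\nabla u_i\|_{L^r}\lesssim2^i(M2^{-i\kappa})^{1-2/p}$. By H\"older's inequality, the sum is bounded by
\[
C\|g\|_{B^\alpha_{p,p}}M^{2-2/p}\sum_{i\le j}2^{-j(\alpha+\kappa)}\,2^{i(1-\kappa+2\kappa/p)}.
\]
The series converges when $\alpha+\kappa>\max\{0,1-\kappa+2\kappa/p\}$, which is \eqref{eq:uniq}.
\end{proof}

\end{document}
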